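\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Rp}{\mathbb{R}_+^\times}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Cen}{Centr}

\begin{document}

\title[The range of the fundamental group]{The range of the fundamental group of simple $C^*$-algebras with unique trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subgroup of $\Rp$ is the fundamental group of a separable simple $C^*$-algebra with unique densely defined lower semicontinuous trace if and only if it is Polishable. The algebra can be chosen exact. Under finite nuclear dimension and the UCT, the groups that occur are precisely $\Rp$ and its countable subgroups, and each countable subgroup comes from an AF algebra. We also show that the Polishable subgroups are precisely the fundamental groups of $\mathrm{II}_1$ factors with separable predual. This answers a question of Murray and von Neumann.
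\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a $\mathrm{II}_1$ factor with separable predual. When Murray and von Neumann \cite{MN} defined the fundamental group $\F(M)$, they asked which subgroups of $\Rp$ arise in this way. The hyperfinite factor gives $\Rp$. Connes \cite{Co} found factors for which $\F(M)$ is countable, and Popa \cite{Po1} obtained every countable subgroup. The first uncountable proper subgroups were realized by Popa and Vaes \cite{PV1}, \cite{PV2}, and Deprez \cite{De} gave explicit constructions. Popa and Vaes also observed that $\F(M)$ is always \emph{Polishable}, that is, it has a Polish group topology for which the inclusion into $\Rp$ is continuous. They did not expect this condition to be sufficient \cite[Remark 2.2]{PV1}.

Nawata and Watatani \cite{NW}, \cite{NW2} defined the fundamental group $\F(A)$ of a unital simple $C^*$-algebra $A$ with unique trace. They proved that the groups arising from separable unital algebras are the countable ones, and they asked whether nuclear algebras suffice for this \cite[Remark 3.7]{NW2}. Nawata \cite{Na} extended the definition to $\sigma$-unital simple $C^*$-algebras whose densely defined lower semicontinuous trace is unique up to a scalar. He showed that $\Rp$ itself occurs for separable stably projectionless algebras, both nuclear and non-nuclear \cite[Theorem 4.17]{Na}. (See also \cite{KK}.) As far as we know, no other uncountable group has been realized by a separable $C^*$-algebra.

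In this paper we determine the range of the invariant. We prove that a subgroup of $\Rp$ is the fundamental group of a separable simple $C^*$-algebra with unique trace if and only if it is Polishable, and that exact algebras suffice (Theorem \ref{thm:main}). The proof has two parts. In Section \ref{sec:crossed} we attach a $C^*$-algebra to a minimal action of an amenable group on a locally compact space with unique invariant measure. Its fundamental group consists of the constants by which the \emph{homeomorphisms} commuting with the action scale the measure. This rests on a rigidity theorem of Popa and Vaes, together with a spectral gap argument that recovers the topology of the space. In Section \ref{sec:actions} we construct actions for which these constants form a prescribed group.

The examples just described are not nuclear. For algebras of finite nuclear dimension satisfying the UCT, we show that the range consists of $\Rp$ and its countable subgroups (Theorem \ref{thm:nuclear}). The restriction is a direct consequence of the classification theorem of Gong and Lin \cite{GL}. The countable groups are realized by unital AF algebras, which answers the question of Nawata and Watatani. We do not determine the range for arbitrary nuclear algebras.

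Finally we prove that every Polishable subgroup of $\Rp$ is the fundamental group of a $\mathrm{II}_1$ factor with separable predual (Theorem \ref{thm:factor}). Hence the question of Murray and von Neumann and its $C^*$-algebraic analogue have the same answer.

\section{Polishable subgroups and centralizers}\label{sec:pre}
We say that a simple $C^*$-algebra $A$ has \emph{unique trace} if it has a nonzero densely defined lower semicontinuous trace $\tau$, and every such trace is a multiple of $\tau$. Let $\K$ be the algebra of compact operators on $\ell^2$. Put $\hat\tau=\tau\otimes\mathrm{Tr}$, and $d_\tau(h)=\lim_n\hat\tau(h^{1/n})$ for $h\in(A\otimes\K)_+$. For $\sigma$-unital $A$, the fundamental group $\F(A)$ consists of the ratios $d_\tau(h_1)/d_\tau(h_2)$, where $0<d_\tau(h_i)<\infty$ and the hereditary subalgebras of $A\otimes\K$ generated by $h_1$ and $h_2$ are isomorphic.

For $\alpha\in\Aut(A\otimes\K)$, define $\md(\alpha)$ by $\hat\tau\circ\alpha=\md(\alpha)\hat\tau$. By \cite[Proposition 4.20]{Na},
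\begin{equation}\label{eq:scaling}
\F(A)=\md(\Aut(A\otimes\K)).
\end{equation}
In particular $\F(A)$ is invariant under stable isomorphism. If $A$ is separable and $A\otimes\K$ has a nonzero projection, then $\F(A)$ is countable \cite[Corollary 4.10]{Na}.

The next proposition is the analogue of \cite[Proposition 2.1]{PV1}.

\begin{pro}\label{pro:necessary}
Let $A$ be a separable simple $C^*$-algebra with unique trace. Then $\F(A)$ is Polishable.
\end{pro}
\begin{proof}
The group $\Aut(A\otimes\K)$ is Polish in the point-norm topology. Choose $a\geq0$ with $\hat\tau(a)=1$. Both $\md(\alpha)=\hat\tau(\alpha(a))$ and $\md(\alpha)^{-1}=\hat\tau(\alpha^{-1}(a))$ are lower semicontinuous in $\alpha$, so $\md$ is continuous. By \eqref{eq:scaling}, it induces a continuous bijective homomorphism of the Polish group $\Aut(A\otimes\K)/\ker(\md)$ onto $\F(A)$.
\end{proof}

For a sequence $w=(w_k)_{k\in\N}$ of positive numbers, put
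\[
\ell^1(w)=\Big\{n=(n_k)\in\Z^\N:\ \sum_k|n_k|w_k<\infty\Big\}.
\]
The following lemma adapts the usual proof that separable Banach spaces are quotients of $\ell^1$. (See \cite{GP} for related results on abelian Polish groups.)

\begin{lem}\label{lem:presentation}
Let $G$ be a Polishable subgroup of $\Rp$. There exist $t_k\in\log G$ and $w_k>0$ such that $|t_k|\leq w_k$, every tail of $(t_k)$ is dense in $\log G$, and
\[
\log G=\Big\{\sum_kn_kt_k:\ n\in\ell^1(w)\Big\}.
\]
\end{lem}
\begin{proof}
The abelian Polish group $\log G$ has a complete compatible invariant metric $d$. Put $\|t\|=d(t,0)+|t|$. This defines another complete compatible invariant metric. Choose a sequence $(t_k)$ all of whose tails are dense for this metric, and put $w_k=\|t_k\|+2^{-k}$. If $n\in\ell^1(w)$, then $\sum n_kt_k$ converges in $\log G$, and hence to the same limit in $\R$.

Conversely, let $t\in\log G$. Choose $k_1<k_2<\cdots$ with $\|t-\sum_{i\leq m}t_{k_i}\|<2^{-m}$ for all $m$. Then $\|t_{k_m}\|<3\cdot2^{-m}$ for $m\geq2$. Hence the indicator function $n$ of $\{k_1,k_2,\dots\}$ belongs to $\ell^1(w)$, and $t=\sum n_kt_k$.
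\end{proof}

Let a countable group $\Lambda$ act ergodically on a standard $\sigma$-finite measure space $(Y,\eta)$, preserving $\eta$. Freeness of an action will always mean freeness almost everywhere. We denote by $\Cen(Y)$ the group of nonsingular automorphisms of $Y$ that commute with $\Lambda$. By ergodicity, each $\Delta\in\Cen(Y)$ satisfies $\eta(\Delta E)=\md(\Delta)\eta(E)$ for a constant $\md(\Delta)$.

\begin{ex}\label{ex:translation}
Let $\Lambda$ be a countable dense subgroup of a second countable locally compact group $L$, acting by left translations. This action is free and minimal. An invariant Radon measure is invariant under all of $L$, so it is a multiple of left Haar measure. In particular the action is ergodic. If $\Delta\in\Cen(L)$, then $l\mapsto l^{-1}\Delta(l)$ is $\Lambda$-invariant and hence constant almost everywhere. Thus $\Cen(L)$ consists of the right translations.
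\end{ex}

\begin{Def}
An action of a countable amenable group $\Lambda$ by homeomorphisms of a second countable locally compact space $Y$ is \emph{admissible} if it is minimal, it has a nonzero invariant Radon measure $\eta$ that is unique up to a scalar, $\eta$ is infinite and nonatomic, and the action on $(Y,\eta)$ is free. We denote by $\Cen_{\rm top}(Y)$ the group of homeomorphisms of $Y$ commuting with $\Lambda$.
\end{Def}

For an admissible action $\eta$ has full support. Its uniqueness implies that it is ergodic and that $\Cen_{\rm top}(Y)\subset\Cen(Y)$.

\section{Automorphisms of crossed products}\label{sec:crossed}
Fix an admissible action of $\Lambda$ on $(Y,\eta)$. Put
\[
\Gamma=\Gamma_0*\Gamma_1*\Gamma_2*\cdots,\qquad \Gamma_n=\mathrm{SL}_3(\Z),\qquad\widetilde\Gamma=\Gamma*\Lambda .
\]
Recall that $\mathrm{SL}_3(\Z)$ is a perfect ICC group with property (T). We let $\widetilde\Gamma$ act on $Y$, with $\Gamma$ acting trivially. Given an action of $\widetilde\Gamma$ on a probability space $(X,\mu)$, we use the diagonal action on $X\times Y$ and put
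\[
M=L^\infty(X\times Y)\rtimes\widetilde\Gamma .
\]
The canonical unitaries are denoted by $u_g$. Each $\Delta\in\Cen(Y)$ defines an automorphism $\theta_\Delta$ of $M$ that fixes every $u_g$ and sends $f\in L^\infty(X\times Y)$ to $f\circ(\mathrm{id}\times\Delta^{-1})$.

We need two known theorems. The first is a special case of \cite[Lemma 3.3 and Theorem 3.5]{PV2}.

\begin{thm}[Popa--Vaes]\label{thm:PV}
There exists a free measure preserving action of $\widetilde\Gamma$ on a standard probability space $(X,\mu)$ with the following properties.
\begin{itemize}
\item[(a)] Its restriction to each $\Gamma_n$ is conjugate to a Bernoulli action.
\item[(b)] Its restriction to $\Gamma$ is ergodic, and $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ has relative property (T).
\item[(c)] If a nonsingular partial automorphism $\phi$ of $X$ sends $\Gamma$-equivalent points to $\widetilde\Gamma$-equivalent points, then $\phi(x)\in\widetilde\Gamma x$ almost everywhere.
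\end{itemize}
For any free measure preserving action satisfying (b) and (c), every automorphism of the $\mathrm{II}_\infty$ factor $M$ has the form $\Ad u\circ\sigma\circ\theta_\Delta$, where $u\in M$ is unitary, $\sigma$ is the identity on $L^\infty(X\times Y)$, and $\Delta\in\Cen(Y)$.
\end{thm}

The second is a special case of \cite[Theorem 0.1]{Po2}.

\begin{thm}[Popa]\label{thm:cocycle}
Consider a Bernoulli action of an infinite group with property (T). Every measurable cocycle for this action with values in the unitary group of a finite von Neumann algebra with separable predual is cohomologous to a homomorphism.
\end{thm}

We first choose a topological model for $X$.

\begin{lem}\label{lem:model}
The action in Theorem \ref{thm:PV} can be chosen to be an action by homeomorphisms of a compact metrizable space $X$, in such a way that $\Gamma$ acts minimally and $\mu$ is the only $\Gamma$-invariant probability measure.
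\end{lem}
\begin{proof}
Start with a free action satisfying (a)--(c). We may conjugate the action of each $\Gamma_n$ by an element of its own full group. This does not change the orbits of $\Gamma_n$, $\Gamma$ or $\widetilde\Gamma$, so it preserves (a)--(c). It also preserves freeness, because a reduced word for the new action agrees at almost every point with some reduced word of the same length for the old action.

Let $E\subset X$ be measurable, and let $T\in\Gamma_n$ have infinite order. We claim that, after such a conjugation of $\Gamma_n$,
\begin{equation}\label{eq:uniform}
\Big\|\frac1m\sum_{j=1}^m1_E\circ T^j-\mu(E)\Big\|_\infty\longrightarrow0 .
\end{equation}
By (a), $T$ is ergodic. By the Jewett--Krieger theorem \cite{Kr}, it is isomorphic to a uniquely ergodic homeomorphism of a Cantor set in $\R$. In this model, intersecting with a suitable interval gives a set $E'$ of measure $\mu(E)$ with null boundary. Then $1_{E'}$ lies between continuous functions whose integrals are arbitrarily close, so \eqref{eq:uniform} holds for $E'$. Since $\Gamma_n$ is ergodic, an element of its full group maps $E'$ onto $E$. Conjugation by this element proves the claim.

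Let $\mathcal B_0$ be a countable dense subalgebra of the measure algebra that is invariant under $\Gamma_0$ and $\Lambda$. At step $n\geq1$, select $E_n\in\mathcal B_{n-1}$ and conjugate $\Gamma_n$ so that \eqref{eq:uniform} holds for $E_n$. Then let $\mathcal B_n$ be the smallest algebra containing $\mathcal B_{n-1}$ that is invariant under $\Gamma_0,\dots,\Gamma_n$ and $\Lambda$. All these algebras are countable. By a diagonal enumeration we can arrange that every element of $\mathcal B=\bigcup_n\mathcal B_n$ is selected at some step.

Now replace $X$ by the Stone space of $\mathcal B$. The measure $\mu$ has full support on this space, and for every clopen set $E$ some $T\in\Gamma$ satisfies \eqref{eq:uniform}. Hence $\mu$ is the only $\Gamma$-invariant probability measure, and every $\Gamma$-orbit meets every nonempty clopen set.
\end{proof}

With $X$ as in Lemma \ref{lem:model}, define
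\[
A=C_0(X\times Y)\rtimes_r\widetilde\Gamma\subset M .
\]
Let $\tau$ be the trace given by $\mu\times\eta$. The GNS representation of $\tau$ generates $M$.

\begin{pro}\label{pro:simple}
The $C^*$-algebra $A$ is separable, exact and simple, and it has unique trace.
\end{pro}
\begin{proof}
The countable group $\widetilde\Gamma$ is a free product of exact groups, so it is exact. Hence $A$ is separable and exact. (See \cite{BO}.) The group $\Gamma$ acts minimally on $X$ and trivially on $Y$, and $\Lambda$ acts minimally on $Y$. Therefore $\widetilde\Gamma$ acts minimally on $X\times Y$. The action is topologically free, because it is free for a measure of full support. Thus $A$ is simple by \cite{AS}.

Let $\tau'$ be a densely defined lower semicontinuous trace on $A$. It is finite on the Pedersen ideal, so it restricts to an invariant Radon measure $\nu$ on $X\times Y$. Invariance under $\Gamma$ gives $\nu=\mu\times\eta'$ for a Radon measure $\eta'$. Invariance under $\Lambda$ then gives $\eta'=c\eta$ for some $c\geq0$.

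Let $g\neq e$ and $f\in C_c(X\times Y)$. Write $f=f_1f_2$ with $|f_1|=|f_2|=|f|^{1/2}$. The Cauchy--Schwarz inequality gives $|\tau'(fu_g)|\leq\int|f|\,d\nu$. If the support of $f$ is disjoint from its translate by $g$, then $\tau'(fu_g)=\tau'(f_2u_gf_1)=0$. Such functions span a dense subspace of $L^1(\nu)$, since the fixed point set of $g$ is null. Hence $\tau'(fu_g)=0$ for all $f$.

Let $(e_m)$ be an increasing approximate unit in $C_c(X\times Y)$. The bounded functionals $\tau'(e_m\,\cdot\,e_m)$ and $c\tau(e_m\,\cdot\,e_m)$ agree on a dense subalgebra, and hence on $A$. For $a\geq0$, lower semicontinuity gives $\tau'(a)=\sup_m\tau'(e_mae_m)$, and likewise for $\tau$. Therefore $\tau'=c\tau$.
\end{proof}

Put $\widetilde M=M\,\overline\otimes\,B(\ell^2)$ and $N=L^\infty(Y)\,\overline\otimes\,B(\ell^2)$. We write $u_g$ for $u_g\otimes1$. Every automorphism of $A\otimes\K$ scales $\hat\tau$, so it extends to an automorphism of $\widetilde M$.

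\begin{lem}\label{lem:form}
Every automorphism $\alpha$ of $\widetilde M$ has the form $\Ad u\circ(\theta\otimes\mathrm{id})$, where $u\in\widetilde M$ is unitary, $\theta\in\Aut(M)$, and for some $\Delta\in\Cen(Y)$,
\[
\theta(u_g)=u_g\quad(g\in\Gamma_0),\qquad\theta(f)=f\circ\Delta^{-1}\quad(f\in L^\infty(Y)).
\]
\end{lem}
\begin{proof}
The infinite projections $1\otimes e_{11}$ and $\alpha(1\otimes e_{11})$ are equivalent. Hence after an inner perturbation $\alpha$ fixes $1\otimes B(\ell^2)$ pointwise, and so it comes from an automorphism of $M$. By Theorem \ref{thm:PV} we may assume that this automorphism is $\sigma\circ\theta_\Delta$.

Since $L^\infty(X\times Y)$ is maximal abelian, $\sigma(u_g)=c_gu_g$ for unitaries $c_g\in L^\infty(X\times Y)$, and $c_{gh}=c_g\,g(c_h)$. The group $\Gamma_0$ acts trivially on $Y$. We can therefore regard $(c_g)_{g\in\Gamma_0}$ as a cocycle for the Bernoulli action of $\Gamma_0$ on $X$ with values in the unitary group of $L^\infty(Y)$. A homomorphism from the perfect group $\Gamma_0$ to this abelian group is trivial. By Theorem \ref{thm:cocycle} there is a unitary $v\in L^\infty(X\times Y)$ with $c_g=v^*g(v)$ for $g\in\Gamma_0$. Take $\theta=\Ad v\circ\sigma\circ\theta_\Delta$.
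\end{proof}

Even when $\alpha$ preserves $A\otimes\K$, the lemma gives no control on $u$ in norm. The following estimate allows us to do without such control.

Let $E:\widetilde M\to N$ be the trace preserving conditional expectation. Note that $E(A\otimes\K)=C_0(Y)\otimes\K$. Fix a finite symmetric generating set $S$ of $\Gamma_0$ containing $e$, and put
\[
T(x)=\frac1{|S|}\sum_{g\in S}u_gxu_g^*\qquad(x\in\widetilde M).
\]
The map $T$ is an $N$-bimodule map, and $E\circ T=E$.

\begin{lem}\label{lem:gap}
There is $\kappa<1$ such that $\|E(T^m(z)^*T^m(z))\|\leq\kappa^{2m}\|z\|^2$ for all $m\in\N$ and all $z\in\widetilde M$ with $E(z)=0$.
\end{lem}
\begin{proof}
Since $\Gamma_0$ is ICC and is a free factor of $\widetilde\Gamma$, every $g\neq e$ in $\widetilde\Gamma$ has infinitely many $\Gamma_0$-conjugates. A vector of $L^2(M)$ that is invariant under conjugation by $\Gamma_0$ therefore lies in $L^2(X\times Y)$. It lies in $L^2(Y)$, because $\Gamma_0$ is ergodic on $X$. Thus the space of invariant vectors in $L^2(\widetilde M)$ is $L^2(N)$. By property (T), and because $e\in S$, the operator $T$ has norm $\kappa<1$ on the orthogonal complement of $L^2(N)$.

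For $b\in N\cap L^2(N)$, the vector $zb$ lies in this complement. Hence
\[
\hat\tau\big(b^*E(T^m(z)^*T^m(z))b\big)=\|T^m(zb)\|_2^2\leq\kappa^{2m}\|z\|^2\,\hat\tau(b^*b).
\]
Since $b$ is arbitrary, the lemma follows.
\end{proof}

\begin{thm}\label{thm:top}
We have $\F(A)=\md(\Cen_{\rm top}(Y))$.
\end{thm}
\begin{proof}
If $\Delta\in\Cen_{\rm top}(Y)$, then $\theta_\Delta$ preserves $A$ and scales $\tau$ by $\md(\Delta)$. This proves one inclusion.

Let $\alpha\in\Aut(A\otimes\K)$, and take $u$, $\theta$ and $\Delta$ as in Lemma \ref{lem:form}. Evaluating the trace on $L^\infty(Y)\otimes e_{11}$ gives $\md(\alpha)=\md(\Delta)$. It remains to show that $\Delta$ agrees almost everywhere with a homeomorphism.

Since $A\otimes\K$ is weakly dense in $\widetilde M$, there is $x_0\in A\otimes\K$ such that $a:=E(u^*x_0)\neq0$. Put $z=u^*x_0-a$, and define
\[
x_{m+1}=\frac1{|S|}\sum_{g\in S}\alpha(u_g)x_mu_g^* .
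\]
Both $u_g$ and $\alpha(u_g)$ are multipliers of $A\otimes\K$, so $x_m\in A\otimes\K$. Since $\alpha(u_g)=uu_gu^*$ for $g\in S$, we have
\[
x_m=uT^m(u^*x_0)=u\,(a+T^m(z)).
\]

Let $f\in C_b(Y)$, and put $d=\theta(f)\otimes1$. This element is central in $N$. Moreover $udu^*=\alpha(f\otimes1)$ is a multiplier of $A\otimes\K$. Hence $C_0(Y)\otimes\K$ contains
\[
E(x_m^*udu^*x_m)=d\,a^*a+d\,'_m,\qquad\text{where }d\,'_m=E\big(T^m(z)^*\,d\,T^m(z)\big).
\]
The cross terms vanish because $E(T^m(z))=0$. By Lemma \ref{lem:gap} and the Cauchy--Schwarz inequality, $\|d\,'_m\|\leq\kappa^{2m}\|d\|\|z\|^2$. It follows that
\[
(\theta(f)\otimes1)\,a^*a\in C_0(Y)\otimes\K\qquad\text{for every }f\in C_b(Y).
\]
Taking $f=1$ shows that $a^*a$ is a nonzero element of $C_0(Y)\otimes\K$. Applying a suitable vector state of $\K$, we find that the closed ideal
\[
J=\{\varphi\in C_0(Y):\ \varphi\,\theta(C_b(Y))\subset C_0(Y)\}
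\]
is nonzero. It is $\Lambda$-invariant because $\Delta$ commutes with $\Lambda$. By minimality $J=C_0(Y)$, which means that $\theta(C_b(Y))\subset C_b(Y)$. The same argument applies to $\alpha^{-1}$ and $\theta^{-1}$. Hence $\theta$ restricts to an automorphism of $C_b(Y)$.

Since $C_0(Y)$ is an essential ideal of $C_b(Y)$, each of $\theta^{\pm1}(C_0(Y))\cap C_0(Y)$ is a nonzero invariant ideal of $C_0(Y)$. Minimality now gives $\theta(C_0(Y))=C_0(Y)$. Therefore $\Delta\in\Cen_{\rm top}(Y)$.
\end{proof}

\section{Minimal actions with prescribed scaling constants}\label{sec:actions}
Let $G$ be a dense Polishable subgroup of $\Rp$, and take $(t_k)$ and $(w_k)$ as in Lemma \ref{lem:presentation}. We shall construct an admissible action with $\md(\Cen_{\rm top}(Y))=G$. We begin with an action whose centralizer scales the measure by all positive numbers. We then alter the space over a null set, so that the unwanted elements of the centralizer become discontinuous.

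Let $\widehat\Z$ be the profinite completion of $\Z$. Put
\[
P=\R\times\widehat\Z^{\N},\qquad H=\Big\{\Big(\sum_kn_kt_k,\ n\Big):\ n\in\ell^1(w)\Big\}\subset P,
\]
and let $s:P\to\R$ be the first coordinate. Then $s(H)=\log G$. Let $H_0\subset H$ be the countable subgroup given by finitely supported $n$. It is dense in $P$. Indeed, after prescribing $n_1,\dots,n_m$, we can bring the first coordinate close to any real number by adding a single $t_k$ with $k>m$.

For $r\in\Q$ and $z\in\widehat\Z$, the product $rz$ is well defined in $\Q/\Z$. Let $\Omega$ be the countable set of characters
\[
\chi_{q,r}(t,z)=\exp\Big(2\pi i\Big(qt-\sum_kr_kz_k\Big)\Big)
\]
of $P$, where $q\in\Q\cap[-1,1]$ and $r=(r_k)$ is a finitely supported rational sequence with $|r_k|\leq w_k$. We call a sequence in $\Omega$ \emph{null} if it converges to $1$ pointwise on $H$. The second part of the next lemma is a variant of the fact that a weak$^*$ sequentially continuous functional on $\ell^\infty$ belongs to $\ell^1$.

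\begin{lem}\label{lem:duality}
(i) The set $\{(\chi(h))_{\chi\in\Omega}:h\in H\}$ is separable in $\ell^\infty(\Omega)$.

(ii) Let $p\in P$. If every null sequence converges to $1$ at $p$, then $p\in H$.
\end{lem}
\begin{proof}
If $h\in H$ corresponds to $n\in\ell^1(w)$, then
\begin{equation}\label{eq:char}
\chi_{q,r}(h)=\exp\Big(2\pi i\sum_kn_k(qt_k-r_k)\Big),\qquad|qt_k-r_k|\leq2w_k .
\end{equation}
Hence $|\chi_{q,r}(h)-1|\leq4\pi\sum|n_k|w_k$. So the image of $H_0$ is dense in the set in (i).

By \eqref{eq:char} and dominated convergence, a sequence $(\chi_{q,r^{(m)}})_m$ in $\Omega$ is null whenever $r^{(m)}_k\to qt_k$ for each $k$. Let $p=(t,z)$ satisfy the hypothesis of (ii). We test $p$ against three kinds of such sequences.

First take $q=0$ and $r^{(m)}$ supported at a fixed $k$. We see that the character $r\mapsto\exp(2\pi irz_k)$ of $\Q$ is continuous for the Euclidean topology. It is trivial on $\Z$, so it equals $r\mapsto\exp(2\pi irn_k)$ for an integer $n_k$. Thus $z_k=n_k\in\Z$.

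Next suppose that $\sum|n_k|w_k=\infty$. For each $m$ we can then find a finitely supported rational sequence $r^{(m)}$, vanishing for $k\leq m$, such that $|r^{(m)}_k|\leq w_k$ and $\sum_kr^{(m)}_kn_k\in[1/4,3/4]$. The sequence $(\chi_{0,r^{(m)}})_m$ is null but does not converge to $1$ at $p$. This contradiction shows that $n\in\ell^1(w)$.

Finally fix $q\in\Q\cap[-1,1]$, and choose $\chi_{q,r^{(m)}}\in\Omega$ with $r^{(m)}_k\to qt_k$ for each $k$. Then
\[
1=\lim_m\chi_{q,r^{(m)}}(p)=\exp\Big(2\pi iq\Big(t-\sum_kn_kt_k\Big)\Big).
\]
Since $q$ is arbitrary, $t=\sum n_kt_k$. Therefore $p\in H$.
\end{proof}

We use affine maps to turn translations into scalings of a measure, an idea taken from \cite{PV1}. Let $\Z_2$ be the group of $2$-adic integers. Let $L=P\times\R\times\Z_2$ be the locally compact group with product
\[
(p,x,y)(p',x',y')=(p+p',\ x+e^{-s(p)}x',\ y+y').
\]
Its left Haar measure is $d\eta=e^{s(p)}dp\,dx\,dy$. Let $D$ be the subring of $\R$ generated by $\Q$ and the numbers $e^{\pm t_k}$. Then $H_0\times D\times\Z$ is a countable dense subgroup of $L$.

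Let $\Lambda$ be generated by the left translations by this subgroup and by the map $\iota(p,x,y)=(p,x,-y)$. The group $\Lambda$ is countable and solvable. It preserves $\eta$ and acts freely on $(L,\eta)$. A right translation by $(p_0,c,y_0)$ commutes with $\iota$ exactly when $2y_0=0$, that is, when $y_0=0$. By Example \ref{ex:translation}, the action is admissible and $\Cen(L)$ consists of the maps
\begin{equation}\label{eq:right}
R_{p_0,c}(p,x,y)=(p+p_0,\ x+ce^{-s(p)},\ y),\qquad\md(R_{p_0,c})=e^{s(p_0)},
\end{equation}
where $p_0\in P$ and $c\in\R$.

Put $L'=\{(p,x,y)\in L:y\notin\Z\}$. This set is dense and conull, and it is invariant under $\Lambda$ and all $R_{p_0,c}$. Let $(\chi_j)_{j\geq0}$ be a list of $\Omega$ in which every element occurs infinitely often. Let $v$ be the $2$-adic valuation. For $m\in\Z$ and $h\in H$, define
\[
F_{m,h}(p,x,y)=\chi_{v(y-m)}(p+h).
\]
This function is defined and continuous on the open set $\{y\neq m\}$, which contains $L'$.

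Let $C$ be the $C^*$-algebra of bounded functions on $L'$ generated by $C_0(L)$ and all the sets $C_0(L)F_{m,h}$. It is separable by Lemma \ref{lem:duality}(i). Let $Y$ be its spectrum. Both $\Lambda$ and the maps $R_{h,0}$ with $h\in H$ permute the functions $F_{m,h}$, so they act on $Y$ by homeomorphisms.

\begin{pro}\label{pro:action}
The action of $\Lambda$ on $Y$ is admissible, and $\md(\Cen_{\rm top}(Y))=G$.
\end{pro}
\begin{proof}
Point evaluations identify $L'$ with a dense subset of $Y$. The nondegenerate inclusion $C_0(L)\subset C$ induces a proper equivariant surjection $\pi:Y\to L$. Near any point of $L'$, each generator of $C$ coincides with an element of $C_0(L)$. Hence $\pi$ is one-to-one over $L'$.

Let $Z\subset Y$ be nonempty, closed and invariant. Then $\pi(Z)$ is closed and invariant, so $\pi(Z)=L$. Hence $Z$ contains $L'$, and $Z=Y$. Thus the action is minimal. The measure $\eta$ on $L'$ defines an invariant Radon measure on $Y$. Any invariant Radon measure on $Y$ projects to a multiple of $\eta$, so it is carried by $L'$ and is that multiple of $\eta$. Therefore the action is admissible, and $\pi$ is an isomorphism of measure spaces.

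The maps $R_{h,0}$ with $h\in H$ show that $G\subset\md(\Cen_{\rm top}(Y))$. Conversely, let $\Delta\in\Cen_{\rm top}(Y)$. By \eqref{eq:right}, we have $\pi\circ\Delta=R_{p_0,c}\circ\pi$ almost everywhere for some $p_0$ and $c$. By continuity this holds everywhere, so $\Delta=R_{p_0,c}$ on $L'$. The function $F_{0,0}$ is a multiplier of $C$, so it extends continuously to $Y$. Hence $B=(F_{0,0}\circ\Delta)\,\overline{F_{0,0}}$ is continuous on $Y$, and
\[
B(p,x,y)=\chi_{v(y)}(p_0)\qquad\text{for }(p,x,y)\in L'.
\]

Put $l_j=(0,0,2^j/3)\in L'$, so that $B(l_j)=\chi_j(p_0)$. Every null sequence can be written as $(\chi_{j_i})_i$ with $j_i\to\infty$. For such a sequence:
\begin{itemize}
\item $l_{j_i}$ converges in $L$ to the identity $e$;
\item $F_{m,h}(l_{j_i})\to F_{m,h}(e)$ for $m\neq0$ and $h\in H$;
\item $F_{0,h}(l_{j_i})=\chi_{j_i}(h)\to1$ for $h\in H$.
\end{itemize}
Thus the evaluations at $l_{j_i}$ converge on $C$ to a nonzero character. In other words, $l_{j_i}$ converges to a point $y_*\in Y$, and this point does not depend on the null sequence. Consequently $\chi_{j_i}(p_0)\to B(y_*)$. The sequence consisting of the trivial character shows that $B(y_*)=1$. By Lemma \ref{lem:duality}(ii), $p_0\in H$. Hence $\md(\Delta)=e^{s(p_0)}\in G$.
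\end{proof}

\section{Fundamental groups}
We begin with countable groups. Dimension groups were used to study trace scaling automorphisms in \cite{NW} and \cite{Na2}. We combine them with a classical method for constructing torsion-free abelian groups with few automorphisms, in which subspaces are marked by divisibility by distinct primes. (See, for example, \cite{Fu}.)

\begin{pro}\label{pro:AF}
Every countable subgroup $G$ of $\Rp$ is the fundamental group of a unital simple AF algebra with unique trace.
\end{pro}
\begin{proof}
Let $\Z[G]\subset\Q[G]$ be the abstract group rings, with basis $(\delta_g)_{g\in G}$. Put $I=G\sqcup\{0,\infty\}$, and define linear maps $\psi_i:\Q[G]^2\to\Q[G]$ for $i\in I$ by
\[
\psi_0(a,b)=b,\qquad\psi_\infty(a,b)=a,\qquad\psi_g(a,b)=b-\delta_ga .
\]
Let $U_i=\Z[G]^2\cap\ker\psi_i$. Choose distinct primes $p_i$, and put
\[
K=\Z[G]^2+\sum_{i\in I}\Z[1/p_i]\,U_i\subset\Q[G]^2 .
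\]
Multiplication by $\delta_g$ is an automorphism of $K$. We claim that every automorphism $\phi$ of $K$ is multiplication by some $\pm\delta_g$.

Extend $\phi$ linearly to $\Q[G]^2$. The coefficients of the elements of $\psi_i(K)$ have denominators prime to $p_i$. Hence $U_i\subset\bigcap_mp_i^mK\subset\ker\psi_i$, and so $\phi$ preserves $\ker\psi_i$. The indices $0$, $\infty$ and $1\in G$ show that $\phi=\phi_1\oplus\phi_1$ for a linear automorphism $\phi_1$ of $\Q[G]$. The remaining indices show that $\phi_1$ commutes with every $\delta_g$. So $\phi_1$ is multiplication by a unit of $\Q[G]$. Since $G$ is ordered, comparison of the highest and lowest terms shows that this unit is $q\delta_g$ with $q\in\Q^\times$. Then $qK=K$, so $K$ is divisible by every prime occurring in $q$. But $K$ is not divisible by any $p_i$, by the inclusion above. Nor is it divisible by any other prime, since no other prime occurs in a denominator. Thus $q=\pm1$, which proves the claim.

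Define $\rho:K\to\R$ by $\rho(\sum a_g\delta_g,\,b)=\sum a_gg$, and put $K_+=\{0\}\cup\{\rho>0\}$. The range of $\rho$ contains $\Z[1/p_0]$, so it is dense. Hence $(K,K_+)$ is a simple dimension group, and every positive homomorphism $K\to\R$ is a multiple of $\rho$. By \cite{EHS} it is the ordered $K_0$-group of a unital simple AF algebra $A$, which has unique trace. The order automorphisms of $K$ are the multiplications by $\delta_g$, and $\delta_g$ scales $\rho$ by $g$. By \cite{El} each of them lifts to an automorphism of $A\otimes\K$. Now \eqref{eq:scaling} gives $\F(A)=G$.
\end{proof}

\begin{thm}\label{thm:main}
For a subgroup $G$ of $\Rp$, the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is Polishable.
\item[(ii)] $G=\F(A)$ for a separable simple $C^*$-algebra $A$ with unique trace.
\item[(iii)] $G=\F(A)$ for a separable simple exact $C^*$-algebra $A$ with unique trace.
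\end{itemize}
If $G$ is uncountable, then any such $A$ is stably projectionless.
\end{thm}
\begin{proof}
Clearly (iii) implies (ii), and (ii) implies (i) by Proposition \ref{pro:necessary}. Assume (i). If $G$ is countable, apply Proposition \ref{pro:AF}. Otherwise $G$ is dense, and Proposition \ref{pro:action} gives an admissible action with $\md(\Cen_{\rm top}(Y))=G$. Then (iii) follows from Proposition \ref{pro:simple} and Theorem \ref{thm:top}. The last assertion follows from \cite[Corollary 4.10]{Na}.
\end{proof}

\begin{rem}
We may replace $A$ by the hereditary subalgebra generated by a nonzero positive element of its Pedersen ideal. Hence the trace in Theorem \ref{thm:main} can be taken to be a tracial state.
\end{rem}

\begin{ex}
Let $G=\{e^t:\mathrm{dist}(n!\,t,\Z)\to0\}$. The map $t\mapsto(t,(n!\,t)_n)$ identifies $\log G$ with a closed subgroup of $\R\times c_0(\R/\Z)$, so $G$ is Polishable. It is uncountable, since $\log G$ contains $\sum\varepsilon_n/n!$ for all $\varepsilon_n\in\{0,1\}$. It is proper by dominated convergence, since $\int_0^1\exp(2\pi i\,n!\,t)\,dt=0$. Much more complicated groups also occur, because $\R$ has Polishable subgroups of arbitrarily high Borel rank \cite{Hj}.
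\end{ex}

We turn to classifiable algebras. Gong and Lin \cite[Theorem 1.4]{GL} proved the following. Let $B_1$ and $B_2$ be separable simple stably projectionless $C^*$-algebras of finite nuclear dimension that satisfy the UCT, and assume that their traces vanish on $K_0$. Then $B_1\cong B_2$ provided that $K_*(B_1)\cong K_*(B_2)$ and there is an isomorphism between their cones of densely defined lower semicontinuous traces that preserves the scale $\tau\mapsto\|\tau\|$.

\begin{thm}\label{thm:nuclear}
A subgroup $G$ of $\Rp$ is the fundamental group of a separable simple $C^*$-algebra with unique trace that has finite nuclear dimension and satisfies the UCT if and only if $G$ is countable or $G=\Rp$.
\end{thm}
\begin{proof}
Countable groups occur by Proposition \ref{pro:AF}. The group $\Rp$ is realized by the inductive limit of Razak building blocks in \cite[Theorem 4.17]{Na}.

Conversely, let $A$ be such an algebra, and let $\tau_*:K_0(A)\to\R$ be the pairing with its trace. By \eqref{eq:scaling}, the countable group $\tau_*(K_0(A))$ is invariant under multiplication by $\F(A)$. So $\F(A)$ is countable unless $\tau_*=0$.

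Assume that $\tau_*=0$. Then $A$ is stably projectionless. The hereditary subalgebras of $A\otimes\K$ generated by elements $h$ with $0<d_\tau(h)<\infty$ are stably isomorphic to $A$. For each of them the cone of traces is a ray on which the scale is finite. By the theorem of Gong and Lin they are all isomorphic. Each of them is infinite-dimensional, so it contains arbitrarily many orthogonal nonzero positive elements. Hence $d_\tau$ takes arbitrarily small positive values. By forming countable orthogonal sums in $A\otimes\K$, we see that it takes every positive value. Therefore $\F(A)=\Rp$.
\end{proof}

\begin{rem}
We do not know whether an uncountable proper subgroup of $\Rp$ can be the fundamental group of a separable simple nuclear $C^*$-algebra with unique trace. By Theorem \ref{thm:nuclear} and \cite{CE}, such an algebra would fail either the UCT or $\mathcal Z$-stability.
\end{rem}

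We end with von Neumann algebras. For the action of Section \ref{sec:actions} we have $\md(\Cen(Y))=\Rp$ by \eqref{eq:right}. Hence the factor $M$ of Section \ref{sec:crossed} has fundamental group $\Rp$ and does not detect $G$. To treat factors we use Lemma \ref{lem:presentation} in a different way. The construction is related to the infinite product measures of Aaronson and Nadkarni \cite{AN}, which were used in \cite{PV1}. The difference is that we keep the coordinates separate, and do not add them up to obtain a measure on $\R$.

\begin{lem}\label{lem:product}
Let $G$ be a Polishable subgroup of $\Rp$. There is a free ergodic measure preserving action of a countable amenable group on a standard infinite measure space $Y$ such that $\md(\Cen(Y))=G$.
\end{lem}
\begin{proof}
Take $(t_k)$ and $(w_k)$ as in Lemma \ref{lem:presentation}, and put $m_k=\lceil1/w_k\rceil$. Let $Y_k=\Z\times\R$ and $A_k=\{0,\dots,m_k-1\}\times[0,1]$. Let $\eta_k$ be the measure on $Y_k$ whose density at $(j,x)$ is proportional to $e^{jt_k}$, normalized by $\eta_k(A_k)=1$. Let $D$ be the subring of $\R$ generated by $\Q$ and all $e^{\pm t_k}$. The maps
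\[
(j,x)\mapsto(j+i,\ \pm e^{-it_k}x+b)\qquad(i\in\Z,\ b\in D)
\]
form a countable solvable group $\Lambda_k$, which preserves $\eta_k$ and acts freely. The maps with the plus sign are the left translations by a dense subgroup of $\Z\ltimes\R$. By Example \ref{ex:translation} the action is ergodic, and each element of its centralizer has the form $(j,x)\mapsto(j+n,\ x+ce^{-jt_k})$. Commutation with $(j,x)\mapsto(j,-x)$ forces $c=0$. Thus $\Cen(Y_k)$ is generated by $T_k(j,x)=(j+1,x)$, and $\md(T_k)=e^{t_k}$.

Since $|t_k|(m_k-1)\leq1$, each of the $m_k$ levels of $A_k$ has measure between $1/(em_k)$ and $e/m_k$. The set $A_k\setminus T_k^{-n}A_k$ consists of $\min(|n|,m_k)$ levels. Hence, for $n\in\Z$,
\[
\frac1{2e}\min(1,|n|w_k)\leq\eta_k(A_k\setminus T_k^{-n}A_k)\leq e\min(1,|n|w_k).
\]
Consequently, for $n=(n_k)\in\Z^\N$,
\begin{equation}\label{eq:BC}
\sum_k\eta_k(A_k\setminus T_k^{-n_k}A_k)<\infty\quad\Longleftrightarrow\quad n\in\ell^1(w).
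\end{equation}

Let $Y$ be the set of $y\in\prod_kY_k$ such that $y_k\in A_k$ for all large $k$. It is the increasing union of the sets $Y_1\times\dots\times Y_m\times\prod_{k>m}A_k$. The product measures on these sets define a $\sigma$-finite infinite measure $\eta$ on $Y$. The amenable group $\Lambda=\bigoplus_k\Lambda_k$ acts freely on $Y$ and preserves $\eta$. By ergodicity of each $\Lambda_j$ and Kolmogorov's zero-one law, the functions invariant under all $\Lambda_j$ with $j\neq k$ are exactly the functions of $y_k$. In particular $\Lambda$ acts ergodically.

Let $\Delta\in\Cen(Y)$. It preserves the algebra of functions of $y_k$, and so it induces an element of $\Cen(Y_k)$. Hence $\Delta$ agrees almost everywhere with
\[
\Delta_n(y)=(T_k^{n_k}y_k)_k
\]
for some $n\in\Z^\N$. Since $\Delta$ takes values in $Y$, almost every $y\in\prod_kA_k$ satisfies $T_k^{n_k}y_k\in A_k$ for all large $k$. The coordinates are independent, so the second Borel--Cantelli lemma and \eqref{eq:BC} give $n\in\ell^1(w)$.

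Conversely, let $n\in\ell^1(w)$, and put $B_k=A_k\cap T_k^{-n_k}A_k$. By \eqref{eq:BC} and the first Borel--Cantelli lemma, the sets $W_m=Y_1\times\dots\times Y_m\times\prod_{k>m}B_k$ increase to a conull subset of $Y$. So do the sets $\Delta_n(W_m)$, since they are the corresponding sets for $-n$. If $E=\prod_kE_k$ is a measurable rectangle in $W_m$ with $E_k=B_k$ for all large $k$, then
\[
\eta(\Delta_nE)=\prod_ke^{n_kt_k}\eta_k(E_k)=\exp\Big(\sum_kn_kt_k\Big)\eta(E).
\]
Such rectangles determine the measure on $W_m$. Hence $\Delta_n\in\Cen(Y)$ and $\md(\Delta_n)=\exp(\sum n_kt_k)$. Lemma \ref{lem:presentation} now gives $\md(\Cen(Y))=G$.
\end{proof}

\begin{thm}\label{thm:factor}
For a subgroup $G$ of $\Rp$, the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is Polishable.
\item[(ii)] $G=\F(M)$ for a $\mathrm{II}_1$ factor $M$ with separable predual.
\item[(iii)] $G=\F(L^\infty(X)\rtimes\mathbb F_\infty)$ for a free ergodic measure preserving action of $\mathbb F_\infty$ on a standard probability space $X$.
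\end{itemize}
\end{thm}
\begin{proof}
Clearly (iii) implies (ii), and (ii) implies (i) by \cite[Proposition 2.1]{PV1}. By \cite[Theorem 1.1]{PV2}, condition (iii) holds for every group of the form $\md(\Cen(Y))$, where a countable amenable group acts freely and ergodically on $Y$ and preserves an infinite measure. Hence (i) implies (iii) by Lemma \ref{lem:product}.
\end{proof}

\begin{rem}
The equivalence of (ii) and (iii) was conjectured in \cite{PV1}. The two results quoted in the proof are also proved there for $\mathrm{II}_1$ equivalence relations. Hence the fundamental groups of $\mathrm{II}_1$ equivalence relations are again exactly the Polishable subgroups of $\Rp$.
\end{rem}

\end{document}
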